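\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newcommand\eps{\varepsilon}
\newcommand\E{\mathop{\mathbb{E}}}
\newcommand\R{\mathbb{R}}
\newcommand\Var{\mathrm{Var}}
\title{Optimal Monotonicity Testers via Random Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the non-adaptive one-sided query complexity of testing monotonicity of Boolean functions on $[m]^n$. We prove the following.
\begin{enumerate}
\item For every $m$ and every product measure, $O(\sqrt n\log n/\eps^2)$ non-adaptive queries suffice. The best previous bound for general $m$ was $n^{1/2+o(1)}/\eps^2$, due to Black, Chakrabarty and Seshadhri. Our bound is new on the hypercube as well.
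\item The logarithm is necessary. We give matching upper and lower bounds in all three parameters, for large $n$, all $m\ge2$ and all $m^{-n/4}\le\eps\le\eps_0$.
\item With adaptivity, $O(\sqrt n/\eps^2)$ queries suffice.
\end{enumerate}
We also prove the robust directed Talagrand inequality on $[m]^n$ with an absolute constant, removing the last dependence on $m$.

The analysis of the testers does not use Talagrand's inequality. It rests on an inequality for random walks, which bounds the directed energy of a smoothed version of the function by the distance to monotonicity along a random chain.
\end{abstract}

\section{Introduction}
Write $[m]=\{0,\dots,m-1\}$ and order $[m]^n$ coordinatewise. A \emph{violation} of $f\colon[m]^n\to\{0,1\}$ is a pair $x\le y$ with $f(x)>f(y)$, and $f$ is \emph{monotone} if it has none. For a product measure $\mu=\mu_1\times\dots\times\mu_n$, put
\[
\Delta(f,g)=\Pr_{x\sim\mu}[f(x)\ne g(x)],\qquad \eps(f;\mu)=\min_{g\text{ monotone}}\Delta(f,g).
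\]
We call $f$ \emph{$\eps$-far} if $\eps(f;\mu)\ge\eps$. A \emph{tester} knows $\mu$ and $\eps$ and has query access to $f$. It must reject every $\eps$-far function with probability at least $2/3$ and must never reject a monotone one; thus our testers are one-sided. A tester is \emph{non-adaptive} if it chooses all of its queries in advance. Logarithms are to base $2$.

\subsection{Prior Works}
On the uniform hypercube, the edge tester of~\cite{GGLRS} uses $O(n/\eps)$ queries. After the first sublinear testers~\cite{CS16,CST14}, Khot, Minzer and Safra~\cite{KMS} reached $\tilde O(\sqrt n/\eps^2)$ by proving a robust directed form of Talagrand's isoperimetric inequality. A logarithmic loss in that inequality was later removed in~\cite{PRW}. For constant $\eps$, non-adaptive testers need $\Omega(\sqrt n)$ queries~\cite{FLNRRS}, and $\tilde\Omega(\sqrt n)$ even with two-sided error~\cite{CWX}. Adaptive testers need $\Omega(n^{1/2-c})$ queries for every $c>0$, once $\eps$ is a small enough constant~\cite{CCCPS}.

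On the hypergrid, testers with $O((n/\eps)\log m)$ and $O((n/\eps)\log(n/\eps))$ queries were given in~\cite{DGLRRS} and~\cite{BRY}. The latter paper also shows that for $n=2$ a factor $\log(1/\eps)$ is needed by non-adaptive testers but not by adaptive ones. The exponent of $n$ was lowered to $5/6$ in~\cite{BCS18,BCS20}. Braverman, Khot, Kindler and Minzer~\cite{BKKM} then obtained $\tilde O(\sqrt n\,m^3/\eps^2)$ queries by embedding the grid into a larger hypercube. Independently, Black, Chakrabarty and Seshadhri~\cite{BCS23a} obtained $\tilde O(\sqrt n\,m/\eps^2)$. Both papers prove directed Talagrand inequalities on $[m]^n$, losing factors $m^3\log^2(mn/\eps)$ and $\log m$ respectively. To our knowledge, the best bound for unrestricted $m$ is $n^{1/2+O(1/\log\log n)}/\eps^2$, from~\cite{BCS23b}.

\subsection{Main Results}
The answer has two regimes. Define
\[
Q(n,m,\eps)=\begin{cases}
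\dfrac{\sqrt n}{\eps^2}\,\log(2\eps\sqrt n)&\text{if }\eps\ge1/\sqrt n,\\[2ex]
\dfrac n\eps\,\log\min\Big(m,\dfrac2{\eps\sqrt n}\Big)&\text{if }\eps<1/\sqrt n.
\end{cases}
\]
Note that $Q=O(\sqrt n\log(2n)/\eps^2)$ always.

\begin{thm}\label{thm:upper}
For all $n\ge1$, $m\ge2$, $\eps\in(0,1)$ and every product measure on $[m]^n$, there is a non-adaptive tester that makes $O(Q(n,m,\eps))$ queries.
\end{thm}

This covers the $p$-biased cubes, uniformly in $p$. The bound is tight.

\begin{thm}\label{thm:lower}
There are absolute constants $n_0$ and $\eps_0>0$ such that for all $n\ge n_0$, $m\ge2$ and $m^{-n/4}\le\eps\le\eps_0$, every non-adaptive tester for the uniform measure on $[m]^n$ makes $\Omega(Q(n,m,\eps))$ queries.
\end{thm}

For small constant $\eps$ the complexity is therefore $\Theta(\sqrt n\log n)$, whatever $m$ is. Adaptivity saves the logarithm.

\begin{thm}\label{thm:adaptive}
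For all $n,m,\eps$ and every product measure on $[m]^n$, there is an adaptive tester that makes $O(\sqrt n/\eps^2)$ queries.
\end{thm}

We do not settle the exact complexity with two-sided error, and we do not claim that Theorem~\ref{thm:adaptive} is optimal.

Our last result is isoperimetric. An \emph{$i$-line} is obtained by fixing all coordinates but the $i$th, and a function is \emph{$i$-monotone} if it is non-decreasing on every $i$-line. Let $s_f^-(x)$ be the number of $i$ such that $x$ belongs to a violation inside its $i$-line.

\begin{thm}\label{thm:tal}
Let $\mu$ be a product measure, and let $f,g_1,\dots,g_n\colon[m]^n\to\{0,1\}$ with $g_i$ $i$-monotone. Then
\[
\E_{x\sim\mu}\sqrt{|\{i: f(x)\neq g_i(x)\}|}\ \ge\ \frac{\eps(f;\mu)}{28}.
\]
In particular, $\E_{x\sim\mu}\sqrt{s_f^-(x)}\ge\eps(f;\mu)/28$.
\end{thm}

This contains the robust inequality of~\cite{BCS23a} without its factor $\log m$. Indeed, assign each violation inside a line to one of its endpoints. On an $i$-line, $f$ is monotone on the points that were assigned no violation of that line, and we let $g_i$ be a monotone extension. The number under the root is then at most the number of directions in which $x$ was assigned a violation, and so at most $s_f^-(x)$.

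\subsection{Our Technique}
As in~\cite{BKKM}, we pull $f$ back to a more convenient space by a monotone map. Our space is $\R_+^n$ with the exponential measure, so the dimension does not grow and steps of a walk can be added to one another. The tester samples an increasing random walk and tests the sequence of values along it.

For a Boolean sequence $b$, let $D(b)$ be the least number of entries that must be changed to make it non-decreasing. Write $a_+=\max(a,0)$. The main step is the following \emph{chain inequality}.

\begin{lemma}\label{lem:chain}
Let $F\colon\R_+^n\to\{0,1\}$ be measurable, let $\xi,\xi_1,\xi_2,\dots$ be i.i.d.\ random vectors in $\R_+^n$, and let $T\ge1$. Define
\[
W(x)=\sum_{k=0}^{T-1}\E F(x+\xi_1+\dots+\xi_k).
\]
Fix $x\in\R_+^n$ and put $b_k=F(x+\xi_1+\dots+\xi_k)$. Then
\[
\E\big(W(x)-W(x+\xi)\big)_+^2\ \le\ 24\,\E D(b_0,\dots,b_T).
\]
\end{lemma}

Here is how it is used, ignoring the sizes of the steps. Let each step increase one random coordinate, and take $T\approx\eps\sqrt n$. Such a walk changes the measure by only a small multiple of $\eps$. So either its two ends often form a violation, or $W/T$ is close to $F$ and hence far from monotone in $L^2$. In the second case a directed Poincar\'e inequality shows that the left side of Lemma~\ref{lem:chain} is about $\eps T^2/n$ or more. A random chain then has relative distance $\E D/T\gtrsim\eps^2/\sqrt n$ from monotone, and binary search detects this.

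The Poincar\'e inequality needs steps of all sizes $2^{-j}$. Smaller steps disturb the measure less, so they allow longer walks, and their costs form a geometric series. This is why $m$ disappears from the bound.

Lemma~\ref{lem:chain} is proved in Section~\ref{sec:chain}, the Poincar\'e inequality in Section~\ref{sec:poincare}, and the upper bounds in Section~\ref{sec:testers}. Sections~\ref{sec:lower} and~\ref{sec:tal} prove Theorems~\ref{thm:lower} and~\ref{thm:tal}, and can be read independently of the rest.

\section{The Chain Inequality}\label{sec:chain}
\subsection{Brackets and Random Walks}
We use the bracketing of Greene and Kleitman~\cite{GK}. Scan $b_0,\dots,b_T$ from left to right, and match each $0$ to the nearest unmatched $1$ on its left, if there is one. Let $p_k$ indicate that $b_k$ is a matched $1$, and let $q_k$ indicate that it is a matched $0$.

\begin{fact}\label{fact:bracket}
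The unmatched entries form a non-decreasing sequence, and $\sum_kp_k=\sum_kq_k\le D(b)$. Moreover, $p_k$ depends only on $b_k,\dots,b_T$, and $q_k$ depends only on $b_0,\dots,b_k$.
\end{fact}
\begin{proof}
A $0$ stays unmatched only if no unmatched $1$ precedes it. The matched pairs are disjoint violations, so each forces a change. A $1$ at position $k$ is matched exactly when some block $b_k,\dots,b_l$ has equally many zeros and ones. Whether a $0$ is matched is decided when the scan reaches it.
\end{proof}

Next, let $z_k=z(\xi_k)$ for a bounded real function $z$. Put $y_k=z_1+\dots+z_k$, with $y_0=0$, and $M_k=\max_{0\le j\le k}y_j$. We need Kingman's bound and a form of Kac's identity; the proof of the latter is Dyson's.

\begin{fact}[\cite{Kingman}]\label{fact:kingman}
If $\E z_1=-a<0$, then $\E\sup_{k\ge0}y_k\le\Var(z_1)/(2a)$.
\end{fact}

\begin{fact}[\cite{Kac}]\label{fact:kac}
If $H=H(\xi_1,\xi_2,\dots)$ is bounded and symmetric in $\xi_1,\dots,\xi_k$, then
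\[
\E[(M_k-M_{k-1})H]=\E[(y_k)_+H]/k.
\]
\end{fact}
\begin{proof}
Write $M(z_1,\dots,z_k)$ for $M_k$. If $y_k\le0$ then $M_k=M_{k-1}$, and otherwise $M_k=z_1+M(z_2,\dots,z_k)$. Thus
\[
M_k-M_{k-1}=1_{y_k>0}\big(z_1+M(z_2,\dots,z_k)-M(z_1,\dots,z_{k-1})\big).
\]
Multiply by $H$ and take expectations. By symmetry the last two terms cancel, and $z_1$ may be replaced by $y_k/k$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:chain}}
Let $c(\xi)=(W(x)-W(x+\xi))_+$, $c_k=c(\xi_k)$ and $V=\E c(\xi)^2$. Expanding $W$, and using $\xi_k$ in place of $\xi$ in the $k$th term, gives
\begin{equation}\label{eq:V}
V=\E\big[c(\xi)(W(x)-W(x+\xi))\big]=\E\sum_{k=1}^Tc_k(b_{k-1}-b_k).
\end{equation}
The sum is at most $0$ when $b$ is non-decreasing. In general, changing one entry of $b$ may change it by a lot. We therefore replace the weights $c_k$ by weights $\Phi_k$ whose increments we can control.

\paragraph{The weights.}
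Put $z_k=4+\E c(\xi)-c_k$, which has mean $4$ and variance at most $V$. Define $y_k$ and $M_k$ as above, and let
\[
A_k=M_k-y_k,\qquad B_k=y_k-\inf_{j\ge k}y_j.
\]
Both are non-negative, and Fact~\ref{fact:kingman} applied to $-z$ gives $\E A_k,\E B_k\le V/8$. Set
\[
\alpha_k=A_k-A_{k-1}+z_k=M_k-M_{k-1},\qquad
\beta_k=B_k-B_{k+1}+z_{k+1}=\inf_{j\ge k+1}y_j-\inf_{j\ge k}y_j.
\]
These are non-negative as well. The variable $\beta_k$ depends only on $\xi_{k+1},\xi_{k+2},\dots$, and $\E\beta_k=4$ because $B_k$ and $B_{k+1}$ have the same law. Finally let
\[
\Phi_k=c_k+A_{k-1}+B_k\ge0.
\]
Since $c_{k+1}-c_k=z_k-z_{k+1}$, we have $\Phi_{k+1}-\Phi_k=\alpha_k-\beta_k$.

Let $b^*$ be a non-decreasing Boolean sequence that agrees with $b$ on the unmatched entries, so that $b_k-p_k\le b^*_k\le b_k+q_k$. Summation by parts gives
\begin{align}
0&\ge\sum_{k=1}^T\Phi_k(b^*_{k-1}-b^*_k)=\Phi_1b_0^*-\Phi_Tb_T^*+\sum_{k=1}^{T-1}(\alpha_k-\beta_k)b_k^*\notag\\
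&\ge c_1(b_0-p_0)-c_T(b_T+q_T)-A_{T-1}-B_T+\sum_{k=1}^{T-1}\big[\alpha_k(b_k-p_k)-\beta_k(b_k+q_k)\big].\label{eq:parts}
\end{align}

\paragraph{Taking expectations.}
By Fact~\ref{fact:bracket}, $b_k$ and $q_k$ depend only on $\xi_1,\dots,\xi_k$. They are therefore independent of $\beta_k$ and of $z_{k+1}$, and
\begin{equation}\label{eq:beta}
\E[\beta_k(b_k+q_k)]=\E[z_{k+1}b_k]+4\E q_k.
\end{equation}
By the same fact, $b_k$ and $p_k$ depend on $\xi_1,\dots,\xi_k$ only through their sum. Fact~\ref{fact:kac} with $H=b_k-p_k\ge0$ yields
\begin{equation}\label{eq:alpha}
\E[\alpha_k(b_k-p_k)]\ge\E\Big[\frac{y_k}k(b_k-p_k)\Big]\ge\E[z_kb_k]-8\E p_k-\frac{\E(y_k-8k)_+}k.
\end{equation}
Apply Fact~\ref{fact:kac} with $H=1$, and then Fact~\ref{fact:kingman}, to the steps $z_k-8$. This shows that $\sum_k\E(y_k-8k)_+/k\le V/8$.

Now substitute \eqref{eq:beta} and \eqref{eq:alpha} into the expectation of \eqref{eq:parts}. The terms containing $b$ add up to
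\[
\E\Big[c_1b_0-c_Tb_T+\sum_{k=1}^{T-1}(c_{k+1}-c_k)b_k\Big],
\]
which equals $V$ by \eqref{eq:V}. Hence
\[
V\le\frac{3V}8+\E[c_1p_0+c_Tq_T]+\sum_{k=1}^{T-1}\E[8p_k+4q_k].
\]
Since $c_1p_0\le c_1^2/32+8p_0$ and $c_Tq_T\le c_T^2/16+4q_T$, we get $V\le V/2+12\,\E D(b)$. As $V\le T^2$ is finite, the lemma follows.\qed

\section{A Directed Poincar\'e Inequality}\label{sec:poincare}
In this section and the next we assume that each $\mu_i$ has full support. Deleting values of measure zero does not change $\eps(f;\mu)$, and we never use that the axes have equal length.

For $u\colon[m]^n\to\R$, let $d(u)$ and $d_i(u)$ be its $L^2(\mu)$ distances from the monotone and from the $i$-monotone real functions. Rounding at $1/2$ shows that
\begin{equation}\label{eq:round}
d(f)^2\ge\eps(f;\mu)/4\qquad\text{for Boolean }f.
\end{equation}

\subsection{Tensorization}
Directed $L^2$ Poincar\'e inequalities were proved by Ferreira Pinto~\cite{Fer}, and by Fei and Ferreira Pinto~\cite{FF}, through the decay of energy along a directed heat flow. The next proof is a static version of that idea.

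\begin{lemma}\label{lem:tensor}
For every $u\colon[m]^n\to\R$ we have $d(u)^2\le\sum_id_i(u)^2$.
\end{lemma}
\begin{proof}
Let $\Pi_i$ be the nearest-point projection onto the convex cone of $i$-monotone functions. It is a contraction and acts on each $i$-line separately. It also preserves order. Indeed, if $v\le v'$ are functions on a line with projections $w,w'$, then pointwise
\[
(v-w\wedge w')^2+(v'-w\vee w')^2\le(v-w)^2+(v'-w')^2,
\]
so $w=w\wedge w'$ by uniqueness of the projection. Consequently $\Pi_i$ preserves $j$-monotonicity, and for every $v$,
\[
d_j(\Pi_iv)\le\|\Pi_iv-\Pi_i\Pi_jv\|\le d_j(v).
\]
The function $d_j^2$ is convex and differentiable, with gradient $2r_j$ at $v$, where $r_j=v-\Pi_jv$. Therefore
\[
d_j(v)^2\ge d_j(v-r_i)^2\ge d_j(v)^2-2\langle r_j,r_i\rangle,
\]
that is, $\langle r_i,r_j\rangle\ge0$. Put $\mathcal E=\sum_id_i^2$. We get $\|\sum_ir_i\|^2\ge\mathcal E(v)$, so the gradient of $\sqrt{\mathcal E}$ has norm at least $1$ wherever $\mathcal E>0$.

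For $0<\beta<1$, a minimizer $v$ of $\sqrt{\mathcal E(v)}+\beta\|v-u\|$ must therefore have $\mathcal E(v)=0$. So $v$ is monotone and $\beta\|v-u\|\le\sqrt{\mathcal E(u)}$. Let $\beta\to1$.
\end{proof}

\subsection{The Exponential Measure}
Let $\gamma$ be the measure $e^{-a}\,da$ on $\R_+$, and let $s_j$ be uniform on $[0,2^{-j}]$.

\begin{lemma}\label{lem:line}
For every bounded measurable $v\colon\R_+\to\R$ there is a non-decreasing $w$ on $(0,\infty)$ with
\[
\|v-w\|_{L^2(\gamma)}^2\le72\sum_{j\ge0}\ \E_{a\sim\gamma,\,s_j}\big(v(a)-v(a+s_j)\big)_+^2.
\]
\end{lemma}
\begin{proof}
Assume that the right side is finite. Define $A,B\ge0$ by
\[
A(a)^2=\int_0^1(v(a)-v(a+s))_+^2\frac{ds}s,\qquad B(b)^2=\int_0^{\min(1,b)}(v(b-s)-v(b))_+^2\frac{ds}s,
\]
and put $G=A+B$ and $H(b)=\int_0^bG$. Suppose first that $0<b-a\le1$. Averaging
\[
v(a)-v(b)\le(v(a)-v(z))_++(v(z)-v(b))_+
\]
over $z\in(a,b)$ and using Cauchy--Schwarz gives $v(a)-v(b)\le A(a)+B(b)$. For general $a<b$, cut $[a,b]$ at the points of $t+\mathbb Z$, apply this bound to each piece, and average over $t\in[0,1)$. The result is
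\[
v(a)-v(b)\le A(a)+B(b)+H(b)-H(a).
\]
So the non-decreasing function $w(b)=\sup_{a\le b}(v(a)-A(a)+H(a))$ lies between $v-A+H$ and $v+B+H$. Thus $|v-w|\le G+H$.

In $L^2(\gamma)$ we have $\|B\|\le\|A\|$. Translating a function to the right by $s$ multiplies its norm by $e^{-s/2}$, so Minkowski's inequality gives $\|H\|\le2\|G\|$. Hence $\|v-w\|\le6\|A\|$. Finally, $1/s\le2\sum_{j\ge0}2^j1_{s\le2^{-j}}$ for $0<s\le1$.
\end{proof}

Let $\phi_i\colon\R_+\to[m]$ be the non-decreasing map that carries $\gamma$ to $\mu_i$, and let $\phi=(\phi_1,\dots,\phi_n)$. A \emph{$j$-step} is the random vector $\xi^{(j)}=s_je_i$, with $i$ uniform in $\{1,\dots,n\}$.

\begin{corollary}\label{cor:poincare}
Let $u\colon\R_+^n\to\R$ be bounded and measurable. Let $x\sim\gamma^{\otimes n}$ and $\bar u(y)=\E[u(x)\mid\phi(x)=y]$. Then
\[
d(\bar u)^2\le72\,n\sum_{j\ge0}\E\big(u(x)-u(x+\xi^{(j)})\big)_+^2.
\]
\end{corollary}
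\begin{proof}
Fix $i$ and all coordinates of $x$ except the $i$th, and average $u$ over the fibres of $\phi_i$. This averaging is a contraction and preserves monotonicity. So Lemma~\ref{lem:line} bounds the squared distance of the resulting function on $[m]$ from monotone. The restriction of $\bar u$ to an $i$-line is an average of such functions, and squared distance from a convex set is convex. Therefore
\[
d_i(\bar u)^2\le72\sum_j\E(u(x)-u(x+s_je_i))_+^2.
\]
Sum over $i$ and use Lemma~\ref{lem:tensor}.
\end{proof}

\section{The Testers}\label{sec:testers}
\subsection{Testing a Sequence}
We use the binary search test of~\cite{EKKRV}. Arrange $\{0,\dots,T\}$ in a binary search tree by repeatedly taking medians. The \emph{test at $k$} reads $b_k$ and the entries at the ancestors of $k$, and rejects if it sees a violation. It makes $O(\log 2T)$ non-adaptive queries.

\begin{lemma}\label{lem:search}
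For every Boolean sequence $b$ there is a non-decreasing Boolean sequence $b^\circ$ such that the test at $k$ rejects whenever $b_k\ne b_k^\circ$. An adaptive version has the same guarantee and makes at most $3$ queries in expectation when $k$ is uniform.
\end{lemma}
\begin{proof}
Walk down from the root, going left at a $1$ and right at a $0$. The walk ends in a gap between two positions, or at one end. Let $b^\circ$ be $0$ before this gap and $1$ after it. Then $b^\circ$ agrees with $b$ at the visited nodes.

Suppose that $b_k\ne b_k^\circ$, and let $a$ be the lowest visited ancestor of $k$. If $k<a$, the walk went right at $a$. So $b_a=0$ and $b_k^\circ=0$, and $(k,a)$ is a violation. The case $k>a$ is symmetric.

The adaptive version reads $b_k$ and only the visited ancestors of $k$. The visited node at depth $r$ is an ancestor of at most a $2^{-r}$ fraction of the positions, which gives the bound.
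\end{proof}

\subsection{The Random Chains}
Put $F=f\circ\phi$, so that a query to $F$ is one query to $f$. For $j\ge0$ let
\[
T_j=\lceil\tau2^{j/4}\rceil,\qquad\text{where }\tau=\eps\sqrt n/112.
\]
Let $Y_j$ be a sum of $k_j$ independent $j$-steps, where $k_j$ is uniform in $\{0,\dots,T_j-1\}$. Take the $Y_j$ independent and set $Y=\sum_jY_j$. This sum always converges, since $\sum_jT_j2^{-j}<\infty$. Let $x\sim\gamma^{\otimes n}$ be independent of the $Y_j$. We use the following tests.
\begin{itemize}
\item \textbf{Test $*$.} Reject if $F(x)>F(x+Y)$.
\item \textbf{Test $j$}, for $j\ge0$. Start at $x+Y-Y_j$ and take $T_j$ fresh $j$-steps. Let $b^{(j)}$ be the sequence of the $T_j+1$ values of $F$ along this chain. Run the test at a uniformly random position of $b^{(j)}$.
\end{itemize}
None of these rejects a monotone function. Let $R_*$ and $R_j$ be their rejection probabilities. By Lemma~\ref{lem:search}, $R_j\ge\E D(b^{(j)})/(2T_j)$ for both versions of Test $j$.

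\begin{lemma}\label{lem:tv}
The total variation distance between $x$ and $x+Y$ is at most $\eps/16$.
\end{lemma}
\begin{proof}
The density of $x+\xi^{(j)}$ with respect to $\gamma^{\otimes n}$ is $\frac1n\sum_i\rho(x_i)$, where $\rho(a)=\E_{s_j}[e^{s_j}1_{a\ge s_j}]$. Under $\gamma$, the function $\rho$ has mean $1$ and variance at most $\E e^{s_j}-1\le2^{1-j}$. So one $j$-step moves the law of $x$ by at most $\sqrt{2^{-j}/n}$.

Adding an independent vector to two random vectors does not increase their distance. By the triangle inequality, every partial sum of $Y$ therefore moves the law of $x$ by at most
\[
\sum_j(T_j-1)\sqrt{2^{-j}/n}\le\frac\tau{\sqrt n}\sum_j2^{-j/4}\le\frac{7\tau}{\sqrt n}=\frac\eps{16}.
\]
The bound passes to $Y$, since total variation is lower semicontinuous under weak convergence.
\end{proof}

\begin{lemma}\label{lem:reject}
There is an absolute constant $C$ such that every $\eps$-far $f$ satisfies
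\[
\eps\le C\Big(R_*+\sum_{j\ge0}\frac n{T_j}R_j\Big).
\]
\end{lemma}
\begin{proof}
Let $u(z)=\E F(z+Y)$. By Jensen's inequality and Lemma~\ref{lem:tv},
\[
\|\bar u-f\|^2\le\Pr[F(x)\ne F(x+Y)]=2R_*+\E F(x+Y)-\E F(x)\le2R_*+\eps/16.
\]
Together with \eqref{eq:round} and $d(f)^2\le2\|\bar u-f\|^2+2d(\bar u)^2$, this gives
\begin{equation}\label{eq:far}
\eps/8\le4R_*+2d(\bar u)^2.
\end{equation}
Let $W_j$ be the function $W$ of Lemma~\ref{lem:chain} for $j$-steps and $T=T_j$. Then $u(z)=\E W_j(z+Y-Y_j)/T_j$. Use Jensen's inequality, and then Lemma~\ref{lem:chain} at the starting point $x+Y-Y_j$:
\[
\E\big(u(x)-u(x+\xi^{(j)})\big)_+^2\le\frac{24\,\E D(b^{(j)})}{T_j^2}\le\frac{48R_j}{T_j}.
\]
Corollary~\ref{cor:poincare} and \eqref{eq:far} finish the proof.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:upper} and~\ref{thm:adaptive}}
Let $S=1+\sum_jn/T_j$. In one round, run Test $*$ with probability $1/S$ and Test $j$ with probability $n/(T_jS)$. By Lemma~\ref{lem:reject}, $\lceil3CS/\eps\rceil$ independent rounds reject an $\eps$-far function with probability at least $0.95$. Stop and accept if the number of queries would exceed four times our bound on its expectation. This lowers the rejection probability by at most $1/4$, so it remains to bound the expectation.

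With the adaptive version of Test $j$, the expectation is $O(S/\eps)$. Since $S\le1+7n/\tau=O(\sqrt n/\eps)$, this proves Theorem~\ref{thm:adaptive}.

With the non-adaptive version, the expectation is
\[
O\Big(\frac1\eps+\frac n\eps\sum_{j\ge0}\frac{\log2T_j}{T_j}\Big).
\]
If $\eps\sqrt n\ge1$, then $T_j=\Theta(\eps\sqrt n\,2^{j/4})$ and the sum is $O(\log(2\eps\sqrt n)/(\eps\sqrt n))$. If $\eps\sqrt n<1$, then $O(\log(2/(\eps\sqrt n)))$ indices have $T_j=1$, and the others contribute $O(1)$.

Only the bound $O((n/\eps)\log m)$ remains, which for the uniform measure is from~\cite{DGLRRS}. Pick $y\sim\mu$ and a uniform $i$, and run the test at $y_i$ on the $i$-line through $y$. By Lemma~\ref{lem:search}, \eqref{eq:round} and Lemma~\ref{lem:tensor}, this rejects with probability at least $\frac1n\sum_id_i(f)^2\ge\eps/(4n)$. Repeating it $O(n/\eps)$ times completes the proof of Theorem~\ref{thm:upper}.\qed

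\section{The Lower Bound}\label{sec:lower}
\subsection{Theorem~\ref{thm:lower}: Proof Overview}
We use threshold functions that increase overall but drop by $w$ at a few hidden places. Halfspaces with some negative weights served as hard instances in~\cite{CST14}, and bounding the number of coordinates that a set of queries can probe goes back to~\cite{FLNRRS}.

We let $w$ range over many scales. The chance of finding a violation at scale $w$ is controlled by the edges of length $O(w)$ in a minimum spanning forest of the queries. A single edge is useful at essentially one scale, so the tester pays for each scale separately.

\subsection{The Hard Functions}
Let $k=\lfloor n/3\rfloor$, which we assume is large. Let $\eta=C\eps\le1/8$, where $C\ge1$ is an absolute constant chosen in Lemma~\ref{lem:isfar}. Put $t=\eta\sqrt k$ and $\sigma=m\sqrt k$. A \emph{scale} is a triple $(h,w,p)$ from the following list.
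\begin{description}
\item[Case 1: $t\ge1$.] For each integer $j\ge0$ with $\sqrt t/2\le2^j\le t$, take $h=\lfloor m/2\rfloor$, $w=2^{j+4}h$ and $p=t^24^{-j}/k$. Set $N=1$ and $\lambda=\eta^2/\sqrt k$.
\item[Case 2: $t<1$.] For each power of two $h\ge1$ with $tm/4\le h\le m/2$, take $w=16h$ and $p=1/k$. Set $N=\lceil1/t\rceil$ and $\lambda=\eta/k$.
\end{description}
The number $J$ of scales is $\Omega(\log2t)$ in Case~1 and $\Omega(\log\min(m,2/t))$ in Case~2. Changing $n$ and $\eps$ by constant factors changes $Q$ by at most a constant factor, so
\begin{equation}\label{eq:goal}
J/\lambda=\Omega(Q(k,m,\eta))=\Omega(Q(n,m,\eps)).
\end{equation}
Put $B=h\sqrt k\le\sigma$ and $R=\sigma+B(N-1)\ge BN$. In Case~1 we have $R=\sigma$ and $w\sqrt{pk}=16ht$. In Case~2 we have $h/\eta\le R\le5h/\eta$. It follows in both cases that
\begin{equation}\label{eq:params}
1\le pk\le k,\qquad w\sqrt{pk}\le\sigma,\qquad\frac{pw}h\le32k^{-1/4},\qquad\frac{w\sqrt{pk}}R=\Omega(\eta),\qquad\frac{pw^2}{hR}=O(\lambda).
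\end{equation}

Write $x=(x',x'',x''')$, where $x'$ and $x''$ have $k$ coordinates each. Let $|x''|$ be the sum of the coordinates of $x''$. Since $\eps\ge m^{-n/4}$, we have $N\le m^k$. So we can cut the lexicographic order on $x'''$ into $N$ intervals, each of measure at least $1/(2N)$. The index $\zeta(x)\in[N]$ of the interval containing $x'''$ is the \emph{address} of $x$. It is monotone in $x$ and does not depend on the scale.

Fix a scale. Make each $i\le k$ \emph{active} independently with probability $p$. For active $i$, let $\chi_i(a)=\lfloor(a+r_i)/h\rfloor\bmod2$, with $r_i$ independent and uniform in $[2h]$. For inactive $i$, let $\chi_i=0$. Define
\[
\ell(x')=\sum_{i\le k}\big(x_i-w\chi_i(x_i)\big),\qquad L(x)=\big(\ell(x')-\bar\ell\big)+\Big(|x''|-\frac{k(m-1)}2\Big)+B\zeta(x),
\]
where $\bar\ell$ is the average of $\ell$ over $[m]^k$. Choose $\theta$ uniformly from $[0,R]$, independently of $\chi$, and let $f(x)=1_{L(x)\ge\theta}$.

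\begin{lemma}\label{lem:isfar}
If $C$ is large enough, then at every scale $f$ is $\eps$-far with probability at least $1/48$.
\end{lemma}
\begin{proof}
On the $i$th axis, pair $a$ with $a+h$ whenever both lie in $[m]$, $\chi_i(a)=0$ and $\chi_i(a+h)=1$. These pairs are disjoint. Products of pairs and unpaired values partition $[m]^k$ into subcubes. For $x'\in[m]^k$, let $d$ be the dimension of its subcube and $\ell_0$ the average of $\ell$ on that subcube. Call $x'$, and its subcube, \emph{good} if $d\ge pk/4$ and $|\ell_0-\bar\ell|\le5\sigma$.

For random $\chi$ and uniform $x'$, the variable $d$ is binomial with mean $pk(m-h)/m\ge pk/2\ge1/2$. By the Paley--Zygmund inequality, $d\ge pk/4$ with probability at least $1/12$. Also
\[
\E(\ell_0-\bar\ell)^2\le\E_\chi\Var(\ell)\le k(m^2+pw^2)/2\le\sigma^2.
\]
So $x'$ is good with probability at least $1/12-1/25>1/24$. Hence, with probability at least $1/48$ over $\chi$, at least a $1/48$ fraction of the $x'$ are good. Fix such a $\chi$ and any $\theta\in[0,R]$.

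Some $z\in[N]$ has $|\theta-Bz|\le\sigma$, so at least $\min(N,\sigma/B)$ addresses have $|\theta-Bz|\le2\sigma$. Together they have measure at least $\sigma/(2R)$. Fix $x'''$ with such an address and a good subcube $K$. Consider those $x''$ for which the average of $L$ on $K\times\{(x'',x''')\}$ is within $w\sqrt{pk}/9$ of $\theta$. This confines $|x''|$ to an interval of length $2w\sqrt{pk}/9>3$, lying within $8\sigma$ of its mean.

The law of $|x''|$ is symmetric and unimodal, with standard deviation between $\sigma/4$ and $\sigma/3$. By the Berry--Esseen theorem it gives mass $\Omega(1)$ to values between $8\sigma$ and $9\sigma$ above the mean. So each integer within $8\sigma$ of the mean has mass $\Omega(1/\sigma)$, and the $x''$ under consideration have measure $\Omega(w\sqrt{pk}/\sigma)$.

On each such subcube $K\times\{(x'',x''')\}$, the function $L$ equals its average minus $(w-h)Z/2$, where $Z$ is the sum of the $d$ subcube coordinates written as $\pm1$. By Paley--Zygmund, each of the events $Z\ge\sqrt d/2$ and $Z\le-\sqrt d/2$ has probability at least $3/32$. Since $(w-h)\sqrt d/4>w\sqrt{pk}/9$, the function $f$ takes each value on at least $3/32$ of the subcube. It is also non-increasing there. Harris's inequality then shows that every monotone $g$ satisfies, on this subcube,
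\[
\Pr[f\ne g]\ge\E f\,(1-\E g)+(1-\E f)\E g\ge3/32.
\]
These subcubes are disjoint, so the distance of $f$ from monotone is $\Omega(w\sqrt{pk}/R)=\Omega(\eta)$. The implied constant does not depend on $C$.
\end{proof}

\subsection{Violations and Spanning Forests}
Let $\|x-y\|$ be the $\ell_1$ distance in the first $2k$ coordinates. Fix a set $X$ of at most $q$ queries, where $q\le k^2$ in Case~1. Join every two points of $X$ with the same address by an edge $e=xy$ of length $|e|=\|x-y\|$. Let $\mathcal F$ be a minimum spanning forest of this graph. It does not depend on the scale.

\begin{lemma}\label{lem:forest}
At every scale, the probability that $X$ contains a violation of $f$ is at most
\[
\frac1{200}+O(\lambda)\sum_{e\in\mathcal F:\ |e|\le400w}\frac{|e|}w.
\]
\end{lemma}
\begin{proof}
A \emph{cut} is a pair $(i,a)$ with $i\le2k$ and $1\le a<m$. Two points $x,y$ \emph{cross} it if exactly one of $x_i,y_i$ is at least $a$, so they cross $\|x-y\|$ cuts in all. A cut is \emph{marked} if $i\le k$ and $\chi_i(a-1)\ne\chi_i(a)$. This has probability at most $p/h$.

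\emph{Violations are short.}
Let $\mathcal G$ be the event that for all $x,y\in X$, at most $s=200+\|x-y\|/(2w)$ indices $i$ have $\chi_i(x_i)\ne\chi_i(y_i)$. We claim that $\mathcal G$ fails with probability at most $1/200$. In Case~2 this is Markov's inequality, as the expected number of active indices is $1$. In Case~1, the number of such indices for a given pair is a sum of independent indicators with mean at most $p\|x-y\|/h\le2spw/h$. By Chernoff's bound and \eqref{eq:params}, it exceeds $s$ with probability at most $(2epw/h)^s=O(k^{-50})$. There are at most $k^4$ pairs, and the claim follows.

On $\mathcal G$, any $x\le y$ in $X$ satisfy
\[
L(y)-L(x)\ge\|x-y\|/2-200w+B(\zeta(y)-\zeta(x)).
\]
A violation has $L(y)<\theta\le L(x)$. It therefore crosses a marked cut, has $\|x-y\|\le400w$, and has both values of $L$ within $200w$ of $\theta$. Its two addresses are equal, because $N=1$ in Case~1 and $B>200w$ in Case~2.

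Let $G$ be the graph on $X$ joining points with equal addresses at distance at most $400w$. Let $X_r=\{x\in X:|L(x)-\theta|\le rw\}$, and let $Z_r$ be the set of cuts crossed by edges of $G$ inside $X_r$. We have shown that, on $\mathcal G$, a violation forces $Z_{200}$ to contain a marked cut.

\emph{Decoupling.}
Fix a cut $\kappa=(i,a)$ with $i\le k$. Replacing $\chi_i$ by $0$ changes $L$ by at most $w$ everywhere. Let $Z'$ be the set $Z_{201}$ defined with this modified $L$. Then $Z_{200}\subseteq Z'\subseteq Z_{202}$, and $Z'$ is independent of $\chi_i$. So
\[
\Pr[\kappa\in Z_{200}\text{ and $\kappa$ is marked}]\le\frac ph\Pr[\kappa\in Z_{202}].
\]
The probability of a violation is thus at most $1/200+(p/h)\E|Z_{202}|$.

\emph{Counting cuts.}
Since $\mathcal F$ is a minimum spanning forest, its edges of length at most $400w$ form a spanning tree of each component of $G$. Consider one component, and let $\Lambda$ be the length of its tree. By \eqref{eq:params}, it suffices to show that this component contributes $O(\Lambda w/R)$ to $\E|Z_{202}|$.

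A traversal of the tree orders the component as a path of length at most $2\Lambda$. Split this path into at most $1+2\Lambda/w$ vertex-disjoint subpaths, each of length less than $w$; call them \emph{runs}. Pairs of points in a run cross fewer than $w$ cuts altogether. The oscillation of $L$ on the run is at most $w$ plus $w$ times the number of those cuts that are marked. Its expectation is at most $w+w^2p/h\le2w$. As $\theta$ is uniform and independent of $L$, the run meets $X_{202}$ with probability $O(w/R)$.

If $2\Lambda<w$, there is one run and it crosses at most $2\Lambda$ cuts, so we are done. Otherwise there are at most $4\Lambda/w$ runs. Start from the runs that meet $X_{202}$. Add the edges of $G$ inside $X_{202}$ in this component one at a time, skipping any that would close a cycle. Fewer edges are added than there are runs, and a cut crossed by a skipped edge is also crossed by an edge of the resulting forest. So the component contributes at most $401w$ cuts for each run that meets $X_{202}$. In expectation this is $O(w\cdot(\Lambda/w)\cdot(w/R))$, as required.
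\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}
Consider a non-adaptive tester that makes at most $q$ queries. In Case~1 we have $J/\lambda=O(k^{3/2})$, so by \eqref{eq:goal} we may assume that $q\le k^2$. Answers that contain no violation extend to a monotone function, so the tester can reject only when it finds a violation. By Lemma~\ref{lem:isfar}, at every scale it finds one with probability at least $\frac23\cdot\frac1{48}=\frac1{72}$.

Average Lemma~\ref{lem:forest} over the $J$ scales and over the tester's randomness. The values of $w$ form a geometric progression with ratio $2$, so every edge $e$ satisfies $\sum_{w\ge|e|/400}|e|/w\le800$. Since $\mathcal F$ has fewer than $q$ edges,
\[
\frac1{72}\le\frac1{200}+O\Big(\frac{\lambda q}J\Big).
\]
Thus $q=\Omega(J/\lambda)$, and \eqref{eq:goal} completes the proof.\qed

\section{The Directed Talagrand Inequality}\label{sec:tal}
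We follow the plan of~\cite{KMS,BCS23a}: sort $f$ along a random set of directions, and study the value at a fixed point as a function of that set. These are the tracker functions of~\cite{BCS23a}, where the factor $\log m$ comes from a reduction to functions that are already sorted on half-lines. We avoid that reduction by sorting the functions $g_i$ together with $f$.

It suffices to treat the uniform measure. Indeed, by continuity we may assume that $\mu$ has rational weights. We then pull $f$ and the $g_i$ back to a uniform grid by monotone maps on the axes. The left side of Theorem~\ref{thm:tal} does not change. The distance to monotonicity does not decrease, as one sees by restricting to a random representative of each fibre on each axis (this is the embedding argument of~\cite{BKKM}).

\subsection{Sorting}
Let $S_i$ sort a Boolean function along every $i$-line, as in~\cite{DGLRRS}. This operator preserves order, so it preserves $j$-monotonicity for every $j$. It fixes $i$-monotone functions. The next lemma is a rearrangement inequality of the type studied by Lorentz~\cite{Lorentz}.

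\begin{lemma}\label{lem:sort}
For any Boolean functions $f,g_1,\dots,g_r$ on $[m]^n$ and any $i$,
\[
\E\sqrt{\textstyle\sum_j|S_if-S_ig_j|}\le\E\sqrt{\textstyle\sum_j|f-g_j|}.
\]
In particular, $S_i$ does not increase $\Delta$.
\end{lemma}
\begin{proof}
On $\{0,1\}^{1+r}$, let $\psi(v_0,\dots,v_r)=\sqrt{\sum_{j\ge1}|v_0-v_j|}$. We claim that
\[
\psi(v\wedge v')+\psi(v\vee v')\le\psi(v)+\psi(v').
\]
If $v_0=v_0'$, this holds because a concave function of the size of a set is submodular. If $v_0=1$ and $v_0'=0$, then $\psi(v\vee v')\le\psi(v)$ and $\psi(v\wedge v')\le\psi(v')$. The remaining case is symmetric.

Now sort all $r+1$ functions on a line with the same comparator network. Each comparator replaces the vectors of values $v,v'$ at two points by $v\wedge v'$ and $v\vee v'$. So the sum of $\psi$ over the line never increases.
\end{proof}

We also need the robust undirected Talagrand inequality of~\cite{KMS}. We include a proof by the standard semigroup method.

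\begin{lemma}\label{lem:undirected}
Let $F,G_1,\dots,G_r\colon\{-1,1\}^r\to\{0,1\}$, where $G_i$ does not depend on the $i$th variable. Then $\Var(F)\le\E\sqrt{\sum_i|F-G_i|}$.
\end{lemma}
\begin{proof}
For $0\le\rho<1$ let $T_\rho F(s)=\E F(y)$, where the $y_i\in\{-1,1\}$ are independent with means $\rho s_i$. Then $\frac d{d\rho}T_\rho F(s)=\sum_is_ia_i(s)$, where
\[
a_i(s)=\frac{\E[F(y)(y_i-\rho s_i)]}{1-\rho^2}
\]
does not depend on $s_i$. Bessel's inequality gives $\sum_ia_i(s)^2\le1/(4(1-\rho^2))$. Since $\E[G_is_ia_i]=0$, Cauchy--Schwarz yields
\[
\Var(F)=\int_0^1\E\sum_i(F-G_i)s_ia_i\,d\rho\le\int_0^1\frac{d\rho}{2\sqrt{1-\rho^2}}\cdot\E\sqrt{\textstyle\sum_i|F-G_i|}.
\]
The last integral equals $\pi/4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tal}}
For a set $A$ of directions, put $\Gamma(A)=\E\sqrt{\sum_{i\in A}|f-g_i|}$. Fix an ordering of $A$. For $B\subseteq A$, let $S_B$ apply the operators $S_i$ with $i\in B$ in this order.

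The function $g_i$ stays $i$-monotone under every sort, so $S_Bg_i$ does not depend on whether $i\in B$. For each $x$, we may thus apply Lemma~\ref{lem:undirected} to $F(B)=S_Bf(x)$ and $G_i(B)=S_Bg_i(x)$. Averaging over $x$ and using Lemma~\ref{lem:sort}, we find that independent uniform subsets $B,B'$ of $A$ satisfy
\[
\E\Delta(S_Bf,S_{B'}f)\le2\E_B\E_x\sqrt{\textstyle\sum_{i\in A}|S_Bf-S_Bg_i|}\le2\Gamma(A).
\]
Write $\bar B=A\setminus B$, which is also uniform. The triangle inequality through $S_{B'}f$ gives $\E\Delta(S_Bf,S_{\bar B}f)\le4\Gamma(A)$. The operator $S_{\bar B}$ fixes $S_{\bar B}f$ and does not increase $\Delta$. Hence
\begin{equation}\label{eq:half}
\E\Delta(S_Bf,S_{\bar B}S_Bf)\le2\E\Delta(S_Bf,S_{\bar B}f)\le8\Gamma(A).
\end{equation}

We finish by repeated halving, in the manner of~\cite{KMS,PRW}. Let $\delta(A)$ be the expectation of $\Delta(f,S_Af)$ over a uniformly random ordering of $A$. Moving a uniform subset $B$ to the front of such an ordering produces a uniformly random ordering again. So \eqref{eq:half} and the triangle inequality give
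\[
\delta(A)\le\E_B\delta(B)+8\Gamma(A).
\]
Let $A_r$ contain each direction independently with probability $2^{-r}$. By concavity, $\E\Gamma(A_r)\le2^{-r/2}\Gamma(A_0)$. Also $\E\delta(A_r)\to0$, since $\delta(\emptyset)=0$. Sorting in all directions produces a monotone function, and so
\[
\eps(f;\mu)\le\delta(A_0)\le8\sum_{r\ge0}2^{-r/2}\,\Gamma(A_0)\le28\,\Gamma(A_0).
\]
This is the claimed inequality.\qed

\end{document}
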